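\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Perfect powers among $F_n\pm F_m$]{Perfect powers among $F_n\pm F_m$ and other sums and products of terms of recurrence sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\small
{\sc R\'esum\'e.} Nous montrons qu'il n'existe qu'un nombre fini de puissances parfaites qui soient somme ou diff\'erence de deux nombres de Fibonacci, ce qui n'\'etait connu que sous la conjecture $abc$. Nous traitons aussi d'autres suites r\'ecurrentes binaires \`a racines r\'eelles, ainsi que les produits d'un nombre fix\'e de leurs termes.

\medskip
{\sc Abstract.} We show that only finitely many perfect powers are the sum or difference of two Fibonacci numbers. This was known only under the $abc$ conjecture. Apart from an explicit family of exceptions, the same holds for every binary recurrence with real irrational roots.

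We also show that a product of a fixed number of distinct terms of a binary recurrence with real roots is a perfect power only finitely often. For recurrences of any order with an irrational dominant root greater than $1$, we bound the exponent effectively in both problems.
\end{quote}

\section{Introduction}

This article concerns the perfect powers that can be formed from several terms of a linear recurrence sequence. The case of one term is well understood. Peth\H{o} \cite{Pe} and Shorey and Stewart \cite{SS} proved that a non-degenerate binary recurrence contains only finitely many perfect powers. For the Fibonacci sequence, Bugeaud, Mignotte and Siksek \cite{BMS} showed that the largest is $F_{12}=144$.

Luca and Patel \cite{LP} went on to consider
\begin{equation}\label{eq:fib}
F_n\pm F_m=y^q,\qquad q\ge2 .
\end{equation}
They solved this equation when $n\equiv m \bmod 2$, where the left-hand side factors. They also conjectured a complete list of solutions, the largest non-zero power being
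\[
F_{36}+F_{12}=3864^2 .
\]

Kebli, Kihel, Larone and Luca \cite{KKLL} bounded $n$ in terms of $y$ and showed that the $abc$ conjecture implies finiteness. For the sum, Ziegler \cite{Zi} bounded the number of solutions with a given $y$, and Vukusic and Ziegler \cite{VZ} bounded $y^q$ in terms of the number of Zeckendorf digits of $y$. Without a restriction on $y$, finiteness remained open. We prove it here, and for binary recurrences in general.

Products of terms have a similar history. Brindza, Liptai and Szalay \cite{BLS} and Szalay \cite{Sz} bounded $q$ in
\[
u_{n_1}\cdots u_{n_r}=y^q
\]
when the indices are not too far apart. For Lucas sequences, whose divisibility properties help, Bugeaud, Luca, Mignotte and Siksek \cite{BLMS} proved finiteness when $q$ is a prime greater than $r$. This leaves out the question of when $u_nu_m$ is a square, which McDaniel and Ribenboim \cite{MR} and Granville \cite{Gr} treated under congruence conditions on the parameters. For binary recurrences with real roots, we obtain finiteness for every $r$ with none of these restrictions.

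The difficulty is the same in both problems. If $\alpha$ is the golden ratio, then
\[
\sqrt5\,(F_n+F_m)=\alpha^n\left(1+\alpha^{m-n}\right)\left(1+O(\alpha^{-n})\right).
\]
When $n-m$ is bounded, we are back to one term. When $n-m$ is comparable with $n$, linear forms in logarithms bound $q$, and a theorem of Corvaja and Zannier \cite{CZ1} applies to each fixed $q$. In between, the middle factor is neither constant nor negligible, and its $q$-th root lies in a field that changes with $n-m$.

For perfect powers with few digits, Corvaja and Zannier \cite{CZ2} and Bennett, Bugeaud and Mignotte \cite{BBM} dealt with such a range by means of the Pad\'e approximants to $(1+z)^{1/q}$. Here the root is multiplied by an irrational algebraic constant. So we replace these explicit approximants by approximations to products of binomial series in many variables, constructed with Siegel's lemma. For large $q$, we use them in Gelfond's method, in a form close to Bombieri's \cite{Bo}, giving each factor its own order of vanishing. The observation that numbers close to $1$ are especially favourable in this method goes back to Shorey \cite{Sh}. For fixed $q$, we combine many solutions, as in the work of Roth and of Faltings and W\"ustholz \cite{FW}.

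The second argument is ineffective. So we do not prove that the list of Luca and Patel is complete, only that it omits at most finitely many solutions.

Our results are stated in Section~2. Section~3 collects the non-vanishing lemmas that we need, and Sections~4 and~5 contain the arguments for large $q$ and for fixed $q$. In Section~6, we show that certain polynomials are not powers. The statements about recurrences are then deduced in Sections~7 to~9.

\section{Results}

By a \emph{real binary recurrence} we mean a sequence of integers
\[
u_n=a\alpha^n+b\beta^n\qquad(n\ge0),
\]
where $ab\ne0$, and $\alpha,\beta$ are the roots of $X^2-PX+Q\in\mathbb Z[X]$, with $|\alpha|>|\beta|>0$. We fix a finite set of primes and let $\mathcal S$ be the set of non-zero integers with no other prime factors. Throughout, $s\in\mathcal S$, while $y\ne0$ and $q\ge2$ are integers. All three are unknowns.

\begin{theorem}\label{thm:sum}
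Let $(u_n)$ be a real binary recurrence with $\alpha$ irrational. Leave aside the pairs $(n,m)$ for which $|Q|=1$ and $u_m^2=4abQ^n$. Then
\[
u_n\pm u_m=sy^q
\]
is soluble for only finitely many pairs $n>m\ge0$.
\end{theorem}

\begin{remark}
Some pairs must be left aside, since the Lucas numbers satisfy $L_{4k}+L_0=L_{2k}^2$. The example $u_n=2^n-1$, where $u_{m+1}-u_m=2^m$, shows why we ask that $\alpha$ be irrational.
\end{remark}

\begin{theorem}\label{thm:prod}
Let $(u_n)$ be a real binary recurrence and let $r\ge1$. Then
\[
u_{n_1}\cdots u_{n_r}=sy^q
\]
is soluble for only finitely many tuples $n_1>\cdots>n_r\ge0$.
\end{theorem}

\begin{corollary}\label{cor}
Let $U_n=(\alpha^n-\beta^n)/(\alpha-\beta)$ be a Lucas sequence with $PQ\ne0$ and $P^2>4Q$.

{\rm(a)} If $P^2-4Q$ is not a square, then only finitely many perfect powers are of the form $U_n\pm U_m$. In particular, \eqref{eq:fib} is soluble with $y\neq0$ for only finitely many pairs $n\ge m\ge0$.

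{\rm(b)} The product $U_nU_m$ is a square for only finitely many pairs $n>m\ge1$.
\end{corollary}

The bound for the exponent is effective, and holds for longer sums and for recurrences of higher order. We call a characteristic root \emph{dominant} if it is simple, occurs in $u_n$ with a non-zero coefficient, and exceeds all the other roots in absolute value.

\begin{theorem}\label{thm:exp}
Let $(u_n)$ be a linear recurrence sequence of integers with an irrational dominant root $\alpha>1$, and let $r\ge1$. If
\[
u_{n_1}+\cdots+u_{n_r}=sy^q\qquad\text{or}\qquad u_{n_1}\cdots u_{n_r}=sy^q
\]
with $|y|\ge2$, then $q$ is bounded effectively in terms of $(u_n)$, $r$ and $\mathcal S$.
\end{theorem}

These results rest on two theorems about numbers close to $1$. In them, $K\subset\mathbb C$ is a number field, $\Gamma$ is a finitely generated subgroup of $K^*$, and $K^{*q}$ is the group of $q$-th powers. We normalise the absolute values $\|\cdot\|_w$ of $K$ so that the product formula holds and the absolute logarithmic height is $h(x)=\sum_w\log^+\|x\|_w$. The height of a polynomial is the projective height of its vector of coefficients. We write $t^e=t_1^{e_1}\cdots t_d^{e_d}$.

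\begin{theorem}\label{thm:large}
Suppose that $K\subset\mathbb R$, $r\ge1$ and $0<\delta\le1$. There is an effectively computable $C=C(K,\Gamma,r,\delta)$ with the following property. Let $\xi_1,\ldots,\xi_r\in K^*$ satisfy
\begin{equation}\label{eq:near}
|\xi_j-1|\le\delta^{-1}e^{-\delta h(\xi_j)}\qquad(1\le j\le r).
\end{equation}
If $\xi=\xi_1\cdots\xi_r$ lies in $\Gamma K^{*q}$ for some integer $q>C$, then $h(\xi)\le(\log q)^C$.
\end{theorem}

\begin{theorem}\label{thm:fixed}
Let $q$ be a prime, $\delta>0$ and $f\in K[X_1,\ldots,X_r]$ with $f(0)=1$. Let $x$ run through an infinite sequence in $\Gamma^r$ such that $f(x)\in\Gamma K^{*q}$ and
\[
h(x_j)\to\infty,\qquad |x_j|\le e^{-\delta h(x_j)}\qquad(1\le j\le r).
\]
Then, on a subsequence, we can write $x_j=c_jt^{v_j}$, with $c_j\in\Gamma$ and $v_j\in\mathbb Z^d$ fixed and $t\in\Gamma^d$, in such a way that

{\rm(a)} $h(t^e)\to\infty$ for every non-zero $e\in\mathbb Z^d$, and

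{\rm(b)} $f(c_1T^{v_1},\ldots,c_rT^{v_r})$ is a $q$-th power in $\mathbb C[T_1^{\pm1},\ldots,T_d^{\pm1}]$.
\end{theorem}

\begin{remark}
When the $h(x_j)$ all have the same order of magnitude, this is essentially contained in \cite{CZ1}. The point of Theorem~\ref{thm:fixed} is that no relation between them is required.
\end{remark}

\section{Non-vanishing Lemmas}

We start with Philippon's zero estimate \cite{Ph1,Ph2} on a torus, with a separate order of vanishing for each derivation. We include his argument in the form that we need.

Let $\partial_1,\ldots,\partial_n$ be linear combinations of the operators $X_i\,\partial/\partial X_i$ on $G=(\mathbb C^*)^N$. For $\varphi\in\mathbb Z^N$, define $\varphi(\partial_i)$ by $\partial_iX^\varphi=\varphi(\partial_i)X^\varphi$. If $\Phi\subset\mathbb Z^N$ is a lattice of rank $c$ and $I'$ is a set of $c$ indices, let $\det_{I'}\Phi$ be the absolute value of the corresponding minor of a basis of $\Phi$.

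\begin{lemma}\label{lem:zero}
Let $\gamma\in G$ and let $J$, $T_i$ and $D_i$ be positive integers. Suppose that $R\in\mathbb C[X_1,\ldots,X_N]$ is non-zero, has degree at most $D_i$ in $X_i$, and satisfies
\[
(\partial^\sigma R)(\gamma^j)=0\qquad(0\le j\le NJ,\quad 0\le\sigma_i\le NT_i).
\]
Then there is a subtorus $G'\ne G$ with the following property. Let $\Phi$ be the lattice of characters trivial on $G'$, let $c$ be its rank, and let $\mu$ be the number of distinct cosets $\gamma^jG'$ with $0\le j\le J$. Then
\begin{equation}\label{eq:zero}
\mu\,{\det}_{I'}\Phi\,\prod_{i\in I}(T_i+1)\le c!\prod_{i\in I'}D_i
\end{equation}
whenever $\#I'=c$ and the linear forms $\varphi\mapsto\varphi(\partial_i)$, $i\in I$, are independent on $\Phi$.
\end{lemma}

\begin{proof}
For $0\le k\le N$, let $Z_k\subset G$ be the common zero set of the polynomials $(\partial^\sigma R)(\gamma^jX)$ with $0\le j\le kJ$ and $\sigma_i\le kT_i$. These sets decrease, contain the identity, and have dimension less than $N$. So, for some $k<N$, there is a component $V$ of $Z_{k+1}$ with $\dim V=\dim Z_k$.

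Let $\mathfrak a$ be the ideal generated by the $(\partial^\sigma R)(\gamma^jvX)$ with $v\in V$, $0\le j\le kJ$ and $\sigma_i\le kT_i$. Its zero set is $\{x:xV\subset Z_k\}$. Each such $xV$ is a component of $Z_k$, so this set is a finite union of cosets of the identity component $G'$ of the stabiliser of $V$. Clearly $G'\ne G$.

Let $0\le j\le J$. Since $V\subset Z_{k+1}$, the derivatives $\partial^\sigma$ with $\sigma_i\le T_i$ of the generators, and hence of all elements of $\mathfrak a$, vanish on $\gamma^jG'$. Choose functions $z_i$, for $i\in I$, which vanish on this coset and for which $(\partial_iz_{i'})$ is the identity matrix there. Order the $\sigma$ supported on $I$, with $\sigma_i\le T_i$, by total degree. If we impose the vanishing of $\partial^\sigma$ on the coset for one $\sigma$ after another, we obtain a chain of primary ideals containing $\mathfrak a$. The monomials $z^\sigma$ show that it is strictly decreasing. So $\mathfrak a$ has length at least $\prod_{i\in I}(T_i+1)$ along each of the $\mu$ cosets.

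The projection of a coset onto the coordinates outside $I'$ has degree $\det_{I'}\Phi$. Thus \eqref{eq:zero} is B\'ezout's inequality in $(\mathbb P^1)^N$, in the form which counts isolated components with their lengths \cite[Proposition~3.3]{Ph1}.
\end{proof}

Next we state Faltings' product theorem \cite{Fa}; see also \cite{Ev2}. That theorem places the point $t$ on a proper product subvariety of bounded degree and height. The formulation below follows on taking a hypersurface through a proper factor, by means of its Chow form, and then the norm of its equation to $K$.

\begin{lemma}\label{lem:product}
Given $N$ and $\epsilon>0$, there is a constant $c$ with the following property. Divide $N$ variables into $\ell\geq2$ blocks. Let $R$ be a non-zero polynomial over $K$ of total degree at most $d_k$ in the $k$-th block, where $d_k/d_{k+1}\ge c$. Suppose that $t=(t^{(1)},\ldots,t^{(\ell)})\in K^N$ is a zero of every partial derivative of $R$ whose orders $j_1,\ldots,j_\ell$ in the blocks satisfy $\sum j_k/d_k\le\epsilon$.

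Then some $t^{(k)}$ is a zero of a non-zero polynomial over $K$ of degree at most $c$ and height at most $c\,(h(R)+d_1)/d_k$.
\end{lemma}

The last lemma will rule out this conclusion. Let $S$ consist of the infinite places of $K$ and those at which some element of $\Gamma$ is not a unit.

\begin{lemma}\label{lem:units}
Let $t$ run through a sequence in $\Gamma^d$ and let $\eta\to\infty$ along it. Suppose that $h(t^e)\gg_e\eta$ for every non-zero $e\in\mathbb Z^d$. Let $R$ be a non-zero Laurent polynomial over $K$, which may vary with $t$, with exponents in a fixed finite set and $h(R)=o(\eta)$. Then $R(t)\ne0$ for all but finitely many terms of the sequence.
\end{lemma}

\begin{proof}
Evertse \cite[Theorem~1]{Ev1} proved that there are only finitely many projective points $z=(z_0:\cdots:z_n)$, with $S$-integer coordinates, such that $\sum z_i=0$, no proper subsum vanishes, and $\sum_i\sum_{w\in S}\log\|z_i\|_w\le h(z)/2$.

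Scale the coefficients of $R$ to be algebraic integers of height $o(\eta)$. If $R(t)=0$, let $z$ be formed from the terms of a minimal vanishing subsum. The double sum is then $o(\eta)$, while $h(z)\gg\eta$. So this can happen only finitely often.
\end{proof}

\section{Proof of Theorem~\ref{thm:large}}

In this section, implied constants depend effectively on $K,\Gamma,r$ and $\delta$ only, and $q$ is large in terms of these.

\subsection*{Separating the scales}
We consider numbers $\theta_1,\ldots,\theta_n\in K^*$, an index $\rho$ with $0\le\rho\le n$, and integers $A\ge\log q$, $0\le k_i<q$ and $1\le H_1\le\cdots\le H_n$ such that
\begin{gather*}
\theta_1^{k_1}\cdots\theta_n^{k_n}\in K^{*q},\qquad h(\theta_i)\le AH_i,\qquad h\bigl(\xi/(\theta_{\rho+1}\cdots\theta_n)\bigr)\le A,\\
H_i=1\ \text{ for } i\le\rho,\qquad\quad k_i=1\ \text{ and }\ |\theta_i-1|\le Ae^{-H_i}\ \text{ for } i>\rho .
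\end{gather*}
To begin with, take $A=\lceil\log q\rceil$, let $\theta_1,\ldots,\theta_\rho$ generate $\Gamma$, and let the other $\theta_i$ be the $\xi_j$ in order of height, with $H_i=1+\lfloor\delta h(\theta_i)\rfloor$. Put $\kappa=2n^2+5n+3$ for this initial $n$.

We apply the following operations for as long as possible, replacing $A$ by $A^{\kappa+2}$ after each.

(1) If $\theta_i=1$ for some $i>\rho$, delete it.

(2) If $H_{\rho+1}\le A^\kappa$, replace $H_{\rho+1}$ by $1$ and increase $\rho$ by one.

(3) If $H_{i+1}\le A^\kappa H_i$ for some $i>\rho$, replace $\theta_i$ and $\theta_{i+1}$ by their product, and attach $H_i$ to it.

(4) Suppose that $\sum_{i\le\rho}e_ik_i\equiv0\bmod q$ for some non-zero $e\in\mathbb Z^\rho$ with $\max|e_i|\le A^\kappa$. Write $e=le'$ with $e'$ primitive, and replace $q$ by $q/\gcd(l,q)$. Now $(k_1,\ldots,k_\rho)$ is congruent modulo $q$ to an integer vector orthogonal to $e'$. The lattice of such vectors has a basis with entries $O(A^\kappa)$. Replace $\theta_1,\ldots,\theta_\rho$ by the $\rho-1$ corresponding monomials in them, and change the $k_i$ accordingly.

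Each operation preserves our conditions and decreases $2n-\rho$. So we stop after $O(1)$ steps, with $A$ at most a fixed power of its initial value, and with $q$ still larger than any fixed power of $A$. If now $n=\rho$, then $h(\xi)\le A$ and the theorem is proved.

We therefore assume that $n>\rho$ and seek a contradiction. For $i>\rho$, we have $H_i>A^\kappa$, so $\theta_i$ is positive. Replacing the other $\theta_i$ by $|\theta_i|$, we may write $\prod\theta_i^{k_i}=\theta_N^q$, where $N=n+1$ and $\theta_N\in K$ is positive. With $d=[K:\mathbb Q]$, we have
\begin{equation}\label{eq:log}
|\log\theta_i|\le3dAe^{-H_i}\qquad(1\le i\le n).
\end{equation}
The point $\gamma=(\theta_1,\ldots,\theta_N)$ has infinite order, as $\theta_n\ne1$.

\subsection*{The auxiliary polynomial}
Put
\[
J=A^{2n+3},\qquad D_N=2A^2(A^2J)^n,\qquad T_i=\frac{U}{AH_i},\qquad D_i=\frac{T_i}{J}\quad(i\le n).
\]
Here $U$ is a multiple of $AJH_1\cdots H_n$ which is large in terms of all the other quantities. We look for a non-zero $R\in\mathbb Z[X_1,\ldots,X_N]$, of degree less than $D_i$ in $X_i$, such that
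\[
F(z)=R\bigl(z_1^q,\ldots,z_n^q,\,z_1^{k_1}\cdots z_n^{k_n}\bigr)
\]
has no term $\prod(z_i-1)^{s_i}$ with $s_i<A^2T_i$ for all $i$.

There are $2A^2$ times as many unknowns as equations. The exponent of $z_i$ in any monomial of $F$ is some $E\le2qD_i$, and
\begin{equation}\label{eq:binom}
\binom{E}{s_i}\le q^{s_i}(1+1/q)^E\le q^{s_i}e^{2D_i}.
\end{equation}
So the coefficients of the equations are at most $e^{O(A^2U)}$. By Siegel's lemma, there is a solution $R$ with coefficients at most $e^{O(U)}$.

Let $0\le j\le NJ$ and $0\le\sigma_i\le NT_i$. Let $\Xi$ be the value of $\frac{z^\sigma}{\sigma!}\frac{\partial^{|\sigma|}F}{\partial z^\sigma}$ at the point $z_i=\theta_i^{j/q}$. If $R=\sum p_eX^e$, then
\[
\Xi=\sum_e p_e\,\gamma^{je}\prod_{i=1}^n\binom{qe_i+k_ie_N}{\sigma_i}\in K .
\]
For $i\le n$, both $T_i\log q$ and $JD_ih(\theta_i)$ are at most $U$, while $JD_Nh(\theta_N)$ does not depend on $U$. So \eqref{eq:binom} gives $h(\Xi)=O(U)$.

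Put $\omega=7dNJA/q$. Since $q\omega D_i=O(U)$, we have $|F|\le e^{O(U)}$ on the polydisc $|z_i-1|\le\omega$. From its Taylor expansion and $H_iA^2T_i=AU$, it follows that
\[
|F(z)|\le e^{-AU+O(U)}\qquad\text{when }|z_i-1|\le\omega e^{-H_i}\text{ for all }i.
\]
By \eqref{eq:log}, this smaller polydisc contains the one with centre $(\theta_i^{j/q})_i$ and radii $e^{-H_i}/q$. As $\sigma_i(H_i+\log q)=O(U)$, Cauchy's estimate gives $|\Xi|\le e^{-AU+O(U)}$. But $A$ is large, and a non-zero $\Xi$ would satisfy $|\Xi|\ge e^{-dh(\Xi)}$. Hence $\Xi=0$.

The operator $z_i\,\partial/\partial z_i$ on $F$ corresponds to
\[
\partial_i=qX_i\frac{\partial}{\partial X_i}+k_iX_N\frac{\partial}{\partial X_N}
\]
on $R$. So we have verified the hypotheses of Lemma~\ref{lem:zero}.

\subsection*{Excluding the subtorus}
Let $\Phi$, $c$ and $\mu$ be as in that lemma, and let $\Phi_0=\{\varphi\in\Phi:\varphi_N=0\}\subset\mathbb Z^n$. We have $\varphi(\partial_i)=q\varphi_i+k_i\varphi_N$. Put $B=N!\,D_N$, so that $B\le A^\kappa<q$.

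If $\Phi=\Phi_0$, then \eqref{eq:zero}, with $I=I'$ and $\det_I\Phi\neq0$, gives $J\le N!$, which is false. So $\Phi_0$ has rank $c-1$, and the last coordinates of the elements of $\Phi$ form a group $g\mathbb Z$ with $g\ge1$. Call a set $I\subset\{1,\ldots,n\}$ of $c-1$ indices a \emph{basis} if $\det_I\Phi_0\ne0$. Notice that $\det_{I\cup\{N\}}\Phi=g\det_I\Phi_0$.

The common kernel of the forms $\varphi(\partial_i)$ is spanned by $\lambda=(k_1,\ldots,k_n,-q)$, and $\mathbb Z^N/\Phi$ is torsion-free. So, if $\lambda\notin\Phi$, we could use \eqref{eq:zero} with $\#I=c$ and $N\in I'$. The left-hand side would grow at least like $U^c$ and the right-hand side only like $U^{c-1}$. Hence $\lambda\in\Phi$ and $g\mid q$.

For any two bases $I$ and $I_0$, \eqref{eq:zero} now gives
\begin{equation}\label{eq:bases}
\mu\,g\,J^{c-1}\,{\det}_{I_0}\Phi_0\le B\prod_{i\in I}H_i\Big/\prod_{i\in I_0}H_i .
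\end{equation}
Taking $I=I_0$, we see that $g\det_I\Phi_0\le B$ for every basis, so $q/g>1$. If $\varphi\in\Phi$ has $\varphi_N=g$, then $\psi=\lambda+(q/g)\varphi$ lies in $\Phi_0$, and $\psi_i\equiv k_i\bmod q/g$.

Let $i>\rho$. Since $\psi_i\ne0$, some basis contains $i$. If another basis did not, the exchange property would give two bases differing only by the exchange of $i$ with some $i'$. Then \eqref{eq:bases} would give $1/B\le H_i/H_{i'}\le B$, and (2) or (3) would still apply. So every basis contains every $i>\rho$.

Suppose that $c-1<n$. Take a basis and one further index. By Cramer's rule, these coordinates satisfy a non-trivial relation $\sum e_i\varphi_i=0$ on $\Phi_0$, whose coefficients are minors of $\Phi_0$. By what we have just shown, $e_i=0$ for $i>\rho$. Applying the relation to $\psi$ gives $\sum ge_ik_i\equiv0\bmod q$, with $|ge_i|\le B$. So (4) would still apply.

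Hence $c=N$, the subtorus is trivial, and $\mu=J+1$. But now \eqref{eq:bases} gives $J^{n+1}\le2N!\,A^{2n+2}J^n$, that is, $A\le2N!$. This contradiction proves the theorem.

\section{Proof of Theorem~\ref{thm:fixed}}

We enlarge $K$ so that it contains all $q$-th roots of the elements of $\Gamma$. It then contains all $q$-th roots of each $f(x)$. We will pass to subsequences freely.

\subsection*{Separating the scales}
Choose a subsequence on which the group $\Lambda$ of those $e\in\mathbb Z^r$ with $x^e$ constant has the largest possible rank. We may assume that $\mathbb Z^r=\Lambda\oplus M$ for some $M$. By Northcott's theorem, $h(x^e)\to\infty$ for every non-zero $e\in M$.

Let $\eta$ be the maximum of $h(x^e)$ over a basis of $M$. We may assume that $h(x^e)/\eta$ converges for every $e\in M$. The $e$ with limit $0$ form a proper direct summand of $M$. We set aside a basis of a complement and repeat the process on this summand.

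In this way, we obtain $x_j=c_jt^{v_j}$, where the coordinates of $t\in\Gamma^d$ are monomials in $x$ and fall into blocks $t^{(1)},\ldots,t^{(\ell)}$. These have scales $\eta_k$ such that
\[
\eta_1\to\infty,\qquad\eta_k=o(\eta_{k+1}),\qquad h\bigl((t^{(k)})^e\bigr)\asymp_e\eta_k\quad(e\ne0).
\]
In particular, (a) holds. Lemma~\ref{lem:units}, applied to one block after another, shows that a fixed non-zero Laurent polynomial over $K$ vanishes at $t$ only finitely often.

The \emph{level} of $j$ is the last block in which $v_j$ has a non-zero entry. If this is $k$, then $h(x_j)\asymp\eta_k$. Let $f_k(T)$ be obtained from $f$ by putting $X_j=c_jT^{v_j}$ when $j$ has level at most $k$, and $X_j=0$ otherwise. So $f_0=1$, $f_\ell$ is the Laurent polynomial in (b), and $f_k(t)\to1$. Write
\begin{equation}\label{eq:ratio}
f_k/f_{k-1}=1+\sum_{e\in E_k}\phi_{k,e}\,(T^{(k)})^e,
\end{equation}
where $E_k$ is finite and the $\phi_{k,e}$ are non-zero rational functions of the earlier blocks.

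Every monomial of $f$ contributing to $f_k-f_{k-1}$ contains a variable of level $k$, and the earlier blocks change its size by a factor $e^{o(\eta_k)}$. So there is $\delta_1>0$ such that
\begin{equation}\label{eq:small}
\log\bigl|(t^{(k)})^e\bigr|\le -4\delta_1\eta_k\qquad(e\in E_k).
\end{equation}
In particular, $E_k$ lies in an open half-space. Let $g_k(T^{(k)})$ be obtained from \eqref{eq:ratio} by evaluating the $\phi_{k,e}$ at $t$. Its coefficients have height $o(\eta_k)$, and $\prod g_k(t^{(k)})=f(x)$.

Assume that (b) fails. Then some $f_k/f_{k-1}$ is not a $q$-th power in $\mathbb C(T)$. So the binomial expansion of its $q$-th root, as a series in $T^{(k)}$, has infinitely many non-zero coefficients. Choose one whose exponent is outside the convex hull of $E_k\cup\{0\}$. We may assume that it does not vanish at $t$. If $g_k$ were the $q$-th power of a Laurent polynomial, that polynomial would have its exponents in the hull, and would be a constant multiple of the binomial expansion. So $g_k$ is not a $q$-th power. As the blocks are disjoint, neither is $g_1\cdots g_\ell$.

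\subsection*{The auxiliary function}
Let $\epsilon>0$ and an integer $m\ge2$ be fixed; we specify them below. The constants $C_1,\ldots,C_4$ will not depend on $m$, and only $C_3$ will depend on $\epsilon$.

We take $m$ terms of our sequence, each much later than the one before, and join them into one point $t\in\Gamma^N$, where $N=md$. This point has $m\ell$ blocks, each with its own variables $T^{(k)}$, Laurent polynomial $g_k$ and scale $\eta_k$. We let the $m$ terms vary so that $\eta_1\to\infty$ and $\eta_k=o(\eta_{k+1})$ for all $k<m\ell$. From now on, $o(\cdot)$ refers to this limit. Let $\eta(l)$ be the scale of the $l$-th variable, and put
\[
H=\eta_{m\ell}^2,\qquad\Delta=H/N .
\]

Let $Y_i$ be the product of the principal branches, near $t$, of $g_k^{1/q}$ over the blocks coming from the $i$-th term. Then $Y_i(t)\in K$ has height $o(H)$. By Kummer theory, the $q^m$ functions $Y^b$, with $b\in\{0,\ldots,q-1\}^m$, are linearly independent over $\mathbb C(T)$.

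Expand $Y^b$ by the binomial theorem, as a series in the products $\prod_k(g_k-1)^{n_k}$. Let $Y^b_*$ be the sum of the terms with $\sum n_k\eta_k\le\Delta$. This is a Laurent polynomial with exponents in
\[
\mathcal G=\Bigl\{e\in\mathbb Z^N:\ \sum_l|e_l|\,\eta(l)\le C_1\Delta\Bigr\}.
\]
Its coefficients have degree at most $\Delta/\eta_k$ in those of $g_k$. Moreover, $\binom{b_i/q}{n}$ has absolute value at most $1$ and denominator dividing $q^{2n}$. So the vector of all the coefficients of all the $Y^b_*$ has height $o(H)$.

We next choose a set of monomials which, at each place, have almost the same size at $t$. Let $\lambda(e)=(\log\|t^e\|_w)_{w\in S}$. For $e\in\mathcal G$, its entries are at most $C_2\Delta$ in absolute value. Let $\mathcal B$ be the set of $e\in\mathbb Z^N$ with $0\le e_l\le H/\eta(l)$ for all $l$. Then
\[
\#(\mathcal B+\mathcal G)\le\bigl(1+2C_1/N+o(1)\bigr)^N\#\mathcal B\le2\exp(2C_1)\,\#\mathcal B .
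\]
Divide $\mathbb R^S$ into cubes of side $\epsilon\Delta$, and divide $\mathcal B$ into classes according to the cube containing $\lambda(e)$. A given point lies in $\mathcal A+\mathcal G$ for at most $(2C_2/\epsilon+2)^{\#S}$ classes $\mathcal A$. Summing over the classes, we find a non-empty one with
\[
\#(\mathcal A+\mathcal G)\le C_3\,\#\mathcal A .
\]
By the product formula, this class also satisfies
\begin{equation}\label{eq:shell}
\sum_w\max_{e\in\mathcal A}\log\|t^e\|_w\le\#S\cdot\epsilon\Delta .
\end{equation}

We choose $m$ so that $q^m\ge2C_3$. Then the identity
\begin{equation}\label{eq:pade}
\sum_{e\in\mathcal A}\sum_b p_{e,b}\,T^eY^b_*=0
\end{equation}
is a linear system with at least twice as many unknowns as equations. The logarithm of the number of unknowns is $o(H)$. By Siegel's lemma over $K$ \cite[Section~2.9]{BG}, there is a non-zero solution $p$ with $h(p)=o(H)$. We put
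\[
F=\sum_{e\in\mathcal A}\sum_b p_{e,b}\,T^eY^b .
\]

\subsection*{The order of vanishing}
Let $j\in\mathbb Z_{\ge0}^N$ satisfy $\sum j_l\eta(l)\le\epsilon\Delta$. Substitute $T_l=t_l(1+Z_l)$ in $F$, and let $\Xi\in K$ be the coefficient of $Z^j$. We claim that $\Xi=0$. Notice that the sum of the entries of $j$, or of any $e\in\mathcal A$, is at most $NH/\eta_1=o(H)$.

After the substitution,
\[
\frac{g_k(T)}{g_k(t)}=1+\sum_{e\in E_k}\tau_{k,e}\bigl((1+Z^{(k)})^e-1\bigr),\qquad\text{where}\quad\sum_{e\in E_k}h(\tau_{k,e})\le C_4\eta_k .
\]
So the coefficient of $Z^j$ in $T^eY^b$ is $t^eY(t)^b$ times a polynomial in the numbers $\tau$. Its degree in those from the $k$-th block is at most the sum of the $j_l$ in that block. These polynomials have rational coefficients, with common denominator $q^{2\sum j_l}$, and the sum of their absolute values is at most $e^{o(H)}$. Therefore, at every place $w$,
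\begin{equation}\label{eq:local}
\log\|\Xi\|_w\le\max_{e,b}\log\|p_{e,b}\|_w+\max_{e\in\mathcal A}\log\|t^e\|_w+r_w,
\end{equation}
where $r_w\ge0$ and $\sum_wr_w\le C_4\epsilon\Delta+o(H)$.

At the place given by $K\subset\mathbb C$, we can do better. On the polydisc $|Z_l|\le1/2$, \eqref{eq:small} gives $|g_k-1|\le e^{-2\delta_1\eta_k}$, and hence
\[
|Y^b-Y^b_*|\le\sum_{\sum n_k\eta_k>\Delta}e^{-2\delta_1\sum n_k\eta_k}\le2e^{-\delta_1\Delta}.
\]
By \eqref{eq:pade}, $F=\sum p_{e,b}T^e(Y^b-Y^b_*)$. So Cauchy's estimate shows that \eqref{eq:local} holds at this place with $r_w$ replaced by $-\delta_1\Delta/[K:\mathbb Q]+o(H)$.

If $\Xi\ne0$, then \eqref{eq:shell} and the product formula give
\[
0\le(\#S+C_4)\,\epsilon\Delta-\frac{\delta_1\Delta}{[K:\mathbb Q]}+o(H).
\]
We fix $\epsilon<1$ so small that $(\#S+C_4)\epsilon<\delta_1/[K:\mathbb Q]$, a condition which does not involve $m$. The claim follows.

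\subsection*{Conclusion}
Take the product of the $q^m$ functions obtained from $F$ by multiplying the $Y_i$ by $q$-th roots of unity. Each factor is non-zero, since the $Y^b$ are linearly independent. So the product is a non-zero Laurent polynomial over $K$. Multiplying by a monomial, we obtain a polynomial $R$ with $h(R)=o(H)$ and of degree at most $d_k=\lceil C_5H/\eta_k\rceil$ in the $k$-th block. Here $C_5$ may depend on $m$.

Near $t$, the polynomial $R$ is $F$ times a holomorphic function. So the claim shows that the hypotheses of Lemma~\ref{lem:product} hold, with $\epsilon/(2C_5N)$ in place of $\epsilon$. Hence some $t^{(k)}$ is a zero of a non-zero polynomial of bounded degree and of height $o(H)/d_k=o(\eta_k)$. This contradicts Lemma~\ref{lem:units}, and so (b) holds.

\section{A Lemma on Polynomials}

\begin{lemma}\label{lem:poly}
Let $q$ be a prime, let the $c_j$ be non-zero algebraic numbers, and let the $e_j$ be positive integers. None of the following is a $q$-th power over $\mathbb C$:

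{\rm(a)} a non-empty product $\prod_j(1+c_jX^{e_j})$ in which the $|c_j|$ are distinct;

{\rm(b)} $1+c_1X^{e_1}+c_2X^{e_2}\pm c_1c_2X^{e_1+e_2}$, where $e_1\ne e_2$;

{\rm(c)} a Laurent polynomial, in any number of variables, with two terms, or with three or four terms whose exponents are not collinear.
\end{lemma}

\begin{proof}
In each case, we suppose the contrary.

(a) Group the factors by the class of their zeros modulo roots of unity. The product over each group is a $q$-th power, so we may assume that there is only one group. After rescaling $X$, all the zeros and all the $c_j$ are roots of unity. Since the original $|c_j|$ were distinct, so are the $e_j$. The lowest non-constant term of the product therefore has a root of unity as its coefficient. But the $q$-th root with constant term $1$ has algebraic integer coefficients, so this coefficient is divisible by $q$.

(b) The $q$-th root is a polynomial in $X^{\gcd(e_1,e_2)}$, so we may assume that $e_1$ and $e_2$ are coprime. As $q$ divides the degree $e_1+e_2$, it divides neither of them. Choose an absolute value on $\overline{\mathbb Q}$ above $q$, and rescale $X$ so that $\max(|c_1|_q,|c_2|_q)=1$. By Gauss's lemma, the $q$-th root is integral. So the reduction of our polynomial is a $q$-th power in characteristic $q$. However, it contains $X^{e_1}$ or $X^{e_2}$.

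(c) A binomial has only simple zeros on the torus. In the other cases, the Newton polytope has an edge containing exactly two of the exponents, and the binomial attached to this edge would be a $q$-th power.
\end{proof}

\section{Proof of Theorem~\ref{thm:exp}}

We also bound $q$ here in the equations of Theorems~\ref{thm:sum} and~\ref{thm:prod}, when $|y|\ge2$. Let $a$ be the coefficient of $\alpha^n$ in $u_n$ and let $K=\mathbb Q(\alpha)$. Then $a\in K\subset\mathbb R$, and $u_n=a\alpha^n+O(\rho^n)$ with $1\le\rho<|\alpha|$. Let $\Gamma$ be generated by $a$, $\alpha$ and $\mathcal S$. Write $W=sy^q$ and let $n_1\ge\cdots\ge n_r$ be the indices.

For a product, we put $\xi_j=u_{n_j}/(a\alpha^{n_j})$. Then $h(\xi_j)\ll1+n_j$ and $|\xi_j-1|\ll(\rho/|\alpha|)^{n_j}$.

For a sum, we put $A_j=\sum_{i\le j}\alpha^{n_i-n_1}\ge1$ and
\[
\xi_j=A_{j+1}/A_j\quad(j<r),\qquad\xi_r=W/(a\alpha^{n_1}A_r).
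\]
For $j<r$, we have $h(\xi_j)\ll1+n_1-n_{j+1}$ and $|\xi_j-1|\le|\alpha|^{n_{j+1}-n_1}$. Also, $h(\xi_r)\ll1+n_1$ and $|\xi_r-1|\ll(\rho/|\alpha|)^{n_1}$. In the case of Theorem~\ref{thm:sum}, we use $A_2=1\pm\alpha^{m-n}$ instead. The same estimates hold, since $|A_2|\ge1-1/|\alpha|$.

In all cases, \eqref{eq:near} holds with $\delta$ independent of the solution, and
\[
\xi=\xi_1\cdots\xi_r=W/(a^k\alpha^\nu)\in\Gamma K^{*q},\qquad\text{where }k\in\{1,r\}\text{ and }\nu\ge n_1 .
\]

We claim that $n_1\ll1+h(\xi)$. If $\alpha$ is irrational, let $x\mapsto x'$ be a non-trivial embedding of $K$ in $\mathbb C$. Then $|\alpha'|<|\alpha|$ and $|\alpha/\alpha'|^\nu\ll|\xi'/\xi|$, which proves the claim. Otherwise, we are in the case of Theorem~\ref{thm:prod}, and $\xi_j=1+(b/a)(\beta/\alpha)^{n_j}\neq0$. There is a place $w$ with $\|\beta/\alpha\|_w>1$. At this place, $\|\xi\|_w\gg\|\beta/\alpha\|_w^{n_1}$, and the claim follows again.

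Since $2^q\le|W|$, we have $q\ll1+n_1$. By Theorem~\ref{thm:large}, either $q\le C$ or $q\ll(\log q)^C$. All the constants are effective, so $q$ is effectively bounded.

\section{Proof of Theorems~\ref{thm:sum} and~\ref{thm:prod}}

Suppose that one of the theorems fails. If $|y|=1$, we may take $q=2$. Otherwise, $q$ is bounded by Section~7, and we replace it by a prime factor. So we have an infinite sequence of solutions with a fixed prime $q$. We let $K=\mathbb Q(\alpha)$, and let $\Gamma$ be generated by $a,b,\alpha,\beta$ and $\mathcal S$.

Two remarks apply whenever we use Theorem~\ref{thm:fixed}. First, we can rescale $t$ so that $(c_1,\ldots,c_r)$ is one of the points $x$. Secondly, $t^{v_j}\to0$ for every $j$, so the $v_j$ lie in an open half-space. We can therefore substitute powers of one variable $X$ for the $T_l$ so that $T^{v_j}=X^{e_j}$, where $e_j\geq1$ and distinct $v_j$ give distinct $e_j$.

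\subsection*{Products}
We may assume that each $n_j$ is constant or tends to infinity. We add to $\Gamma$ the terms $u_{n_j}$ with constant index, which are non-zero. For the other $j$, put $x_j=(b/a)(\beta/\alpha)^{n_j}$. Theorem~\ref{thm:fixed} applies with $f=\prod(1+X_j)$ and shows that $\prod(1+c_jX^{e_j})$ is a $q$-th power. As the $n_j$ are distinct, so are the $|c_j|$. This contradicts Lemma~\ref{lem:poly}(a) and proves Theorem~\ref{thm:prod}.

\subsection*{Sums}
We may assume that the sign $\varepsilon=\pm1$ is fixed. If $k=n-m$ is constant, then
\[
u_{m+k}+\varepsilon u_m=a(\alpha^k+\varepsilon)\alpha^m+b(\beta^k+\varepsilon)\beta^m
\]
is a real binary recurrence in $m$, and Theorem~\ref{thm:prod} applies with $r=1$. So we may assume that $n-m\to\infty$. We write $u_n+\varepsilon u_m=a\alpha^n(1+x_1+x_2+x_3)$, where
\[
x_1=\varepsilon\alpha^{m-n},\qquad x_2=\varepsilon(b/a)\beta^m\alpha^{-n},\qquad x_3=(b/a)\beta^n\alpha^{-n}.
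\]
Both $h(x_1)$ and $-\log|x_1|$ are proportional to $n-m$. The numbers $x_2$ and $x_3$ have height $O(n)$ and tend to zero exponentially in $n$. So Theorem~\ref{thm:fixed} applies, and
\[
R=1+c_1T^{v_1}+c_2T^{v_2}+c_3T^{v_3}
\]
is a $q$-th power. There are two cases.

{\bf (i)} Suppose that $|Q|>1$. If $\alpha^i\beta^j=1$, then taking norms gives $j=-i$, and so $i=j=0$. Since both $n$ and $n-m$ tend to infinity, no non-trivial monomial in $x_1$ and $x_3$ is constant. Thus $v_1$ and $v_3$ are linearly independent. Also $v_2\ne v_3$, as $x_3/x_2=\varepsilon\beta^{n-m}$ is not constant. So either $c_1T^{v_1}+c_2T^{v_2}=0$ and $R$ is a binomial, or $0$, $v_1$ and $v_3$ all occur as exponents in $R$. Both possibilities contradict Lemma~\ref{lem:poly}(c).

{\bf (ii)} Suppose that $|Q|=1$. Then $x_3=\pm x_1x_2$, so $v_3=v_1+v_2$ by Theorem~\ref{thm:fixed}(a), and $c_3=\pm c_1c_2$. Lemma~\ref{lem:poly}(b) forces $v_1=v_2$. Now $R$ is a quadratic polynomial in $T^{v_1}$, and it must have a double root. Hence $(x_1+x_2)^2=4x_3$. Since
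\[
x_1+x_2=\frac{\varepsilon u_m}{a\alpha^n}\qquad\text{and}\qquad x_3=\frac{bQ^n}{a\alpha^{2n}},
\]
this says that $u_m^2=4abQ^n$. These are the pairs that we left aside, so Theorem~\ref{thm:sum} is proved.

\section{Proof of Corollary~\ref{cor}}

The hypotheses ensure that $(U_n)$ is a real binary recurrence, with $ab=-1/(P^2-4Q)$. Part~(b) is the case $r=2$ of Theorem~\ref{thm:prod}.

For part~(a), a pair left aside in Theorem~\ref{thm:sum} would satisfy $(P^2-4Q)U_m^2=4$. This is impossible when $P^2-4Q$ is not a square. So that theorem covers all the non-zero powers with $n\ne m$. If $2U_n=y^q$, then $U_n=2^{q-1}(y/2)^q$, and Theorem~\ref{thm:prod} applies with $r=1$. The Fibonacci numbers are the case $P=1$, $Q=-1$.

\end{document}
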